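\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Zp}{\mathbb{Z}_{(p)}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\BP}{\mathrm{BP}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\THH}{\mathrm{THH}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Fun}{\mathrm{Fun}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\mg}{\mathfrak{m}}
\newcommand{\Ch}{\mathcal{C}}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{The stack of formal groups and the range of\\ chromatic algebraicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

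\begin{document}
\maketitle

\begin{abstract}
For $2p-2>n^2+n$ the $E(n)$-local stable homotopy category is known to be a derived category of sheaves on the stack of formal groups. We prove that this bound is sharp up to an additive constant. If $n^2+n\geq 2p+10$, the triangulated category has no algebraic model of any kind, and for odd $p$ some comodule of finite length is not the homology of a spectrum. At almost every height this determines exactly the primes at which the category is algebraic. We prove the corresponding sharpness for the higher homotopy categories as well.
\end{abstract}

\section{Introduction}

Chromatic homotopy theory studies spectra through the sheaves they define on the stack of formal groups. For the category $\Sp_{E(n)}$ of $E(n)$-local spectra at a prime $p$, the relevant part of the stack is the open substack of formal groups of height at most $n$. Every Landweber exact theory of height $n$ gives a presentation of it, by work of M. Hovey and N. Strickland \cite{HS} and N. Naumann \cite{N}. Naumann motivates his study of the stack by the success of its derived category as an approximation to stable homotopy theory. The subject of this paper is the range in which the approximation is exact.

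In one direction this is well understood. A. K. Bousfield \cite{B} classified the $E(1)$-local spectra at odd primes algebraically, and J. Franke \cite{F} proposed a generalisation to all heights. After work of T. Barthel, T. Schlank and N. Stapleton \cite{BSS} and of P. Pstr\k{a}gowski \cite{P}, Franke's conjecture was proved by I. Patchkoria and Pstr\k{a}gowski \cite{PP}. Write $h_k\Ch$ for the homotopy $k$-category of an $\infty$-category $\Ch$, obtained by $(k-1)$-truncating its mapping spaces, and put $h\Ch:=h_1\Ch$. Their theorem is an equivalence
\begin{equation}\label{franke}
h_k\Sp_{E(n)}\simeq h_k\mathcal{D}(E(n)_*E(n))\qquad\mbox{for}\quad 1\leq k\leq 2p-2-(n^2+n),
\end{equation}
where $\mathcal{D}$ is the derived $\infty$-category of differential comodules. It is compatible with homology, so in this range every comodule is the homology of a spectrum. For $k\geq 3$ the resulting equivalence of homotopy categories is triangulated.

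The number $n^2+n$ enters (\ref{franke}) as a cohomological dimension, and the proof works because certain obstruction groups are zero. It gives no information once these groups are non-zero. The negative results are of a different nature. The two $\infty$-categories are never equivalent for $n\geq 1$ \cite{BSS}. At $p=2$ the Moore spectrum rules out an algebraic model, and at height one there is even a rigidity theorem, due to C. Roitzheim \cite{R}. At odd primes, L. Nave's non-existence theorem for Smith--Toda complexes \cite{Nave} exploits elements of order $p$ in the Morava stabiliser group, and these first occur at height $p-1$. This leaves the heights from about $\sqrt{2p}$ to $p-2$, where the stabiliser group has no $p$-torsion. We know of no earlier result deciding whether $h\Sp_{E(n)}$ is algebraic there.

We show that algebraicity ends essentially where (\ref{franke}) ends. Let $p$ be odd and suppose that
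\[ n^2+n\geq 2p+10. \]
Then there is a comodule of finite length which is not the homology of any spectrum. Moreover $h\Sp_{E(n)}$ is not equivalent, as a triangulated category, to the homotopy category of {\em any} pretriangulated differential graded category. For every $n\geq 1$ we also show that $h_k\Sp_{E(n)}$ has no $\Z$-linear model once $k\geq\max(3,\,2p+13-(n^2+n))$. The statements about categories hold for $K(n)$-local spectra too, see Theorem \ref{main}.

We do not settle the cases $2p-4\leq n^2+n\leq 2p+8$, in which $p$ is one of seven consecutive integers. For a set of heights of density one none of these integers is prime, and then, for all $p$,
\[ h\Sp_{E(n)}\mbox{ is an algebraic triangulated category}\iff 2p-2>n^2+n. \]
At height $15$, for example, the category is algebraic if and only if $p\geq 127$.

The proof uses the first $k$-invariant of the ring spectrum of operations in Morava $E$-theory. This is a class in Mac Lane cohomology, and its value on a module depends only on the triangulated category. That idea goes back to D. Benson, H. Krause and S. Schwede \cite{BKS} and to S. Sagave \cite{Sa}. The restriction of the class to $\Z$ distinguishes topology from algebra, cf. D. Dugger and B. Shipley \cite{DS}. The difficulty is to find a module which detects this restriction when the global dimension is barely larger than $2p$.

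There are two steps. First, we construct a diagram of vector spaces on a grid of dimension $2p+8$ which does not lift to $\BP$-modules. The obstruction is a Steenrod operation, as it is in G. Carlsson's solution of the equivariant Moore space problem \cite{Ca}. Secondly, when the stabiliser group is replaced by smaller and smaller open subgroups, the ring of operations converges to a commutative power series ring of dimension $n^2+n$. The directions of the grid can then be realised by the variables of this ring. Ultraproducts are used here much as in patching arguments \cite{Sc}; passing to small subgroups to trivialise an action also occurs in \cite{BHLS}.

The paper is organised as follows. Section \ref{prelim} sets up the obstruction classes. Section \ref{diagrams} constructs the diagram. In section \ref{stabiliser} we turn it into a module over the ring of operations, and section \ref{range} contains the main theorem and its consequences.

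\section{Preliminaries on obstruction classes}\label{prelim}

Unless stated otherwise $p$ is an odd prime, and $q:=2p-2$. Modules are left modules and tensor products are derived. Discrete rings and modules are identified with their Eilenberg--Mac Lane spectra.

For a finite poset $P$ and an $E_1$-ring $A$, let $A[P]$ be the spectral category with objects $P$ whose morphism spectrum from $a$ to $b$ is $A$ if $a\leq b$ and $0$ otherwise. Its modules are the functors from $P$ to $A$-modules, and its free modules are the sums of representable ones. In this section the word ``ring'' includes such rings with finitely many objects. We write $|P|$ for the order complex of $P$.

\subsection{Mac Lane cohomology}

For a discrete ring $\Lambda$ and a bimodule $B$ put
\[ \THH^s(\Lambda,B):=\pi_{-s}\Hom_{\Lambda\otimes_{\mathbb S}\Lambda^{\op}}(\Lambda,B). \]
This is contravariant in $\Lambda$ and covariant in $B$. Given modules $M,M'$ and a pairing $B\otimes_\Lambda M\to M'$, a class $\gamma\in\THH^s(\Lambda,B)$ has a {\em value}
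\[ \gamma(M):=\big(M\stackrel{\gamma\otimes 1}{\longrightarrow}\Sigma^sB\otimes_\Lambda M\longrightarrow\Sigma^sM'\big)\in\Ext^s_\Lambda(M,M'). \]
The value is additive in $\gamma$. It is natural in the ring, in the bimodule, and in the two modules with their pairing.

If $M$ and $M'$ are diagrams of $\Lambda$-modules indexed by $P$, the same formula defines $\gamma(M)\in\Ext^s_{\Lambda[P]}(M,M')$. This is the value of the {\em constant} class $\gamma[P]\in\THH^s(\Lambda[P],B[P])$.

\begin{prop}\label{constant}
Suppose that $|P|$ is contractible. Then restriction to any element of $P$ is an isomorphism $\THH^s(\Lambda[P],B[P])\to\THH^s(\Lambda,B)$, with inverse $\gamma\mapsto\gamma[P]$.
\end{prop}

\begin{proof}
The spectrum of bimodule maps $\Lambda[P]\to B[P]$ is an end over $P$. It is therefore the limit, over the twisted arrow category of $P$, of the constant diagram with value $\Hom_{\Lambda\otimes_{\mathbb S}\Lambda^{\op}}(\Lambda,B)$. The twisted arrow category has the homotopy type of $|P|$.
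\end{proof}

\subsection{The first $k$-invariant of a ring spectrum}

\begin{defn}
An $E_1$-ring $A$ is {\em sparse} if $\pi_iA=0$ for $0<i<q$ and $L:=\pi_qA$ is flat as a right module over $\Lambda:=\pi_0A$. Put $A^+:=\tau_{\geq0}A$. A {\em lift} of a discrete $\Lambda$-module $M$ is an $A^+$-module $Y$ with homotopy only in degrees $0$ and $q$, such that $\pi_0Y=M$ and multiplication $L\otimes_\Lambda M\to\pi_qY$ is bijective.
\end{defn}

Let $A$ be sparse and $I:=\tau_{\geq q}A$. The cofibre sequence $I\to A^+\to\Lambda$ shows that the $\Lambda$-bimodule $\Lambda\otimes_{A^+}\Lambda$ has $\pi_0=\Lambda$ and $\pi_{q+1}=L$, with no homotopy in between. We denote its first $k$-invariant by
\[ \gamma_A\in\THH^{2p}(\Lambda,L). \]
The construction is natural. For a map $A'\to A$ of sparse rings, $\gamma_A$ and $\gamma_{A'}$ have the same image in $\THH^{2p}(\pi_0A',L)$. Also $\gamma_{A[P]}=\gamma_A[P]$.

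Two cases will matter. The spectrum $\BP$ is a sparse ring with $\Lambda=\Zp$ and $L=\Zp v_1$. If $A$ is a $\Zp$-algebra, naturality shows that
\begin{equation}\label{linear}
\gamma_A\mbox{ restricts to zero in }\THH^{2p}(\Zp,L).
\end{equation}

The next result is of the type proved in \cite{BKS} and \cite{Sa}. We include an argument adapted to our definition.

\begin{prop}\label{obstruction}
Let $A$ be sparse and $M$ a discrete $\Lambda$-module.\\
i) The class $\gamma_A(M)\in\Ext^{2p}_\Lambda(M,L\otimes_\Lambda M)$ vanishes if and only if $M$ has a lift.\\
ii) Let $A'$ be sparse too. Suppose given a triangulated equivalence between the homotopy categories of finite $A$-modules and finite $A'$-modules which matches the free generators, and use it to identify $\pi_*A$ with $\pi_*A'$. If $M$ has a resolution by finitely generated free modules, then $\gamma_A(M)=\gamma_{A'}(M)$.
\end{prop}

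\begin{proof}
Choose a free resolution $(F_\bullet,\partial)$ of $M$, and let $\tilde F_i$ be the free $A^+$-module with $\pi_0\tilde F_i=F_i$. A {\em skeleton} consists of $X_0=\tilde F_0$ and distinguished triangles
\[ \Sigma^i\tilde F_{i+1}\longrightarrow X_i\longrightarrow X_{i+1}\longrightarrow\Sigma^{i+1}\tilde F_{i+1}\qquad(0\leq i<q) \]
such that $\Sigma^i\tilde F_{i+1}\to X_i\to\Sigma^i\tilde F_i$ is given by $\partial_{i+1}$.

Skeleta exist. Indeed, by induction $\Lambda\otimes_{A^+}X_i$ is the truncated complex $F_{\leq i}$, and the fibre $I\otimes_{A^+}X_i$ of $X_i\to F_{\leq i}$ is $q$-connective. So $\pi_iX_i=H_i(F_{\leq i})$ for $i<q$, and $\partial_{i+1}$ determines the next attaching map. For $X:=X_q$ the same fibre sequence gives an extension
\begin{equation}\label{extension}
0\longrightarrow L\otimes_\Lambda M\longrightarrow\pi_qX\longrightarrow\ker\partial_q\longrightarrow0.
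\end{equation}

We claim that its class in $\Ext^1_\Lambda(\ker\partial_q,L\otimes_\Lambda M)=\Ext^{q+2}_\Lambda(M,L\otimes_\Lambda M)$ is $\gamma_A(M)$, up to a universal sign. Let $Z$ be the fibre of $X\to\pi_0X=M$. It is $q$-connective and $\pi_qZ=\pi_qX$. The fibre sequence
\[ \Lambda\otimes_{A^+}Z\longrightarrow F_{\leq q}\longrightarrow\Lambda\otimes_{A^+}M \]
therefore gives an extension
\[ 0\longrightarrow\pi_{q+1}(\Lambda\otimes_{A^+}M)\longrightarrow\pi_qX\longrightarrow\ker\partial_q\longrightarrow 0. \]
This is the usual Yoneda representative of the first $k$-invariant of the complex $\Lambda\otimes_{A^+}M=(\Lambda\otimes_{A^+}\Lambda)\otimes_\Lambda M$, which is $\gamma_A(M)$. Tensoring $I\to A^+\to\Lambda$ with $Z\to X\to M$ gives a $3\times3$ diagram which identifies this extension with (\ref{extension}), up to sign. The claim follows.

i) If (\ref{extension}) has a retraction, pushing out $\tau_{\leq q}X$ along it produces a lift. Conversely let $Y$ be a lift. Since $\pi_iY=0$ for $0<i<q$, there is a map $X\to Y$ inducing the identity of $M$. On $\pi_q$ it is a retraction of (\ref{extension}).

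ii) The cells of $X_i$ have dimension at most $i$, so $\pi_jX_i\to\pi_j(A\otimes_{A^+}X_i)$ is bijective for $j\geq i$. Hence every skeleton formed with free $A$-modules is extended from $A^+$, and gives the same extension (\ref{extension}). The two maps of that extension are induced by $\pi_qX_0\to\pi_qX_q\to\pi_q\Sigma^q\tilde F_q$. Thus (\ref{extension}) is described entirely within the triangulated category of finite $A$-modules, and the equivalence preserves it.
\end{proof}

\section{Diagrams which do not lift to $\BP$}\label{diagrams}

In this section we find a diagram of $\F_p$-vector spaces on which $\gamma_{\BP}$ has a non-zero value. The point is to keep the indexing poset small in the following sense. The {\em dimension} $\dim P$ of a finite poset is the least $m$ such that $P$ is isomorphic to a full subposet of $\R^m$ with the product order.

\subsection{Mapping cones of small dimension}

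\begin{prop}\label{poset}
Let $X\subseteq\R^l$ be a compact neighbourhood retract, $Q$ a finite poset and $g:X\to|Q|$ a continuous map. There is a finite poset $P$ with $\dim P\leq l+1+\dim Q$ such that the mapping cone of $g$ is a homotopy retract of $|P|$.
\end{prop}

\begin{proof}
Identify $\R^l$ with the hyperplane $H:=\{z\in\R^{l+1}\mid\sum z_i=0\}$. For $a\in\R^{l+1}$ with $\sum a_i>0$ consider the open simplex
\[ \Delta(a):=\{z\in H\mid z_i<a_i\mbox{ for all }i\}. \]
These simplices form a basis of the topology. A non-empty intersection of two of them is again one of them, and $\Delta(a)\subseteq\Delta(b)$ if and only if $a\leq b$.

Let $\rho:V\to X$ be a retraction of an open neighbourhood. Cover $X$ by finitely many such simplices $\Delta_\lambda\subseteq V$, so small that $g\rho(\Delta_\lambda)$ lies in the open star of some vertex $y_\lambda\in Q$. Their union $\Omega$ is homotopy equivalent to the nerve $\mathcal N$ of the cover. Under this equivalence the simplicial map $\lambda\mapsto y_\lambda$ corresponds to $g\rho$.

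Let $P_1$ be the set of non-empty intersections of the $\Delta_\lambda$, ordered by reverse inclusion. Then $\dim P_1\leq l+1$. The map
\[ \Delta\longmapsto\sigma(\Delta):=\{\lambda\mid\Delta\subseteq\Delta_\lambda\} \]
from $P_1$ to the face poset of $\mathcal N$ has a left adjoint, given by intersection, so it is a homotopy equivalence. The $y_\lambda$ with $\lambda\in\sigma(\Delta)$ form a chain in $Q$; let $f(\Delta)$ be its largest element. Then $f:P_1\to Q$ preserves the order, and $|f|$ corresponds to $g\rho:\Omega\to|Q|$.

Put $P:=P_1\sqcup Q\sqcup\{c\}$, with the additional relations $\Delta<y$ whenever $f(\Delta)\leq y$, and $\Delta<c$ for all $\Delta\in P_1$. This is the Grothendieck construction on $\{c\}\leftarrow P_1\to Q$, so $|P|$ is the mapping cone of $|f|$ \cite{T}. Since $X$ is a retract of $\Omega$, the mapping cone of $g$ is a homotopy retract of $|P|$.

Finally, embed $P_1\subseteq\R^{l+1}$ and $Q\subseteq\R^{\dim Q}$. Choose strict upper bounds $s<s'$ for $P_1$ and $t$ for $Q$. Then
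\[ \Delta\mapsto(\Delta,f(\Delta)),\qquad y\mapsto(s',y),\qquad c\mapsto(s,t) \]
is a full embedding of $P$.
\end{proof}

\subsection{The diagram}

For an integer $r\geq1$, which will be fixed once and for all by the next result, we write $\Box^m$ for the poset $\{0,\ldots,r-1\}^m$.

\begin{theorem}\label{diagram}
There is an $r$ such that for every $m\geq2p+8$ there is a functor $N$ from $\Box^m$ to finite dimensional $\F_p$-vector spaces with
\[ \gamma_{\BP}(N)\neq0\quad\mbox{in}\quad\Ext^{2p}_{\Zp[\Box^m]}(N,N). \]
\end{theorem}

\begin{proof}
{\em The space.} The element $\alpha_1\in\pi_{2p}S^3$ has order $p$ and is detected by the Steenrod operation $\mathcal P^1$. Extend it to a map $g:X\to S^3$ on the Moore space $X:=S^{2p}\cup_pe^{2p+1}$, and let $K$ be the mapping cone. The cells of $K$ have dimensions $0$, $3$, $2p+1$ and $2p+2$. A generator $y\in H^3(K;\F_p)$ is the reduction of an integral class, and
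\begin{equation}\label{steenrod}
\beta\mathcal P^1y\neq0.
\end{equation}

The mapping cylinder of the degree $p$ map of the circle embeds in the join $S^1*S^1=S^3$. Coning off its source in the $4$-ball embeds $S^1\cup_pe^2$ in $\R^4$. Suspending $2p-1$ times embeds $X$ in $\R^{2p+3}$.

Let $Q$ be the poset consisting of the points $(2i,2i+1)$ and $(2i+1,2i)$ of $\R^2$, for $0\leq i\leq3$. Its order complex is the join of four copies of $S^0$, which is $S^3$. Proposition \ref{poset} now gives a poset $P$ with $\dim P\leq2p+6$ such that $K$ is a homotopy retract of $|P|$. Extend $y$ to a class in $H^3(|P|;\F_p)$.

\medskip
{\em The diagram.} Let $F$ be the constant functor $\F_p$ on $P$, so that $H^3(|P|;\F_p)=\Ext^3_{\F_p[P]}(F,F)$. Represent $y$ as the splice of three short exact sequences of finite dimensional functors
\[ 0\longrightarrow J_{i-1}\longrightarrow N_i\longrightarrow J_i\longrightarrow0\qquad(i=1,2,3),\qquad J_0=J_3=F. \]
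Let $T\subseteq\R^2$ consist of the points $(i,i)$ for $0\leq i\leq3$ together with $(i,i-1)$ and $(i-1,i)$ for $1\leq i\leq3$. This poset is a string of three squares, joined at corners. Place $J_i$ at $(i,i)$, $N_i$ at $(i,i-1)$ and $0$ at $(i-1,i)$. The squares commute, and we obtain a functor $N^0$ on $P\times T$.

We have $\dim(P\times T)\leq2p+8$. So for suitable $r$ the poset $P\times T$ embeds fully in $\Box^{2p+8}$, hence in $\Box^m$. Let $N$ be the left Kan extension of $N^0$ to $\Box^m$, formed in vector spaces. It restricts to $N^0$. By Proposition \ref{obstruction}, i) it suffices to show that $N^0$ has no lift to a functor from $P\times T$ to $\BP$-modules.

\medskip
{\em The obstruction.} Suppose there is a lift. We view it as a $T$-shaped diagram in $\Fun(P,\Sp)$ and write $Y_i$ for its value at $(i,i)$. In each of the three squares one corner is zero, and the other three form a short exact sequence on $\pi_0$ and on $\pi_q$. So the squares are pushouts and give maps $Y_i\to\Sigma Y_{i-1}$. Their composite fits into a commutative square
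\begin{equation}\label{square}
\begin{array}{ccc}
Y_3&\longrightarrow&\Sigma^3Y_0\\
\downarrow&&\downarrow\\
F&\stackrel{\pm y}{\longrightarrow}&\Sigma^3F
\end{array}
\end{equation}
whose vertical maps are the truncations.

The functors $Y_0$ and $Y_3$ have $\pi_0=\pi_q=F$. They invert all morphisms and so are local systems of spectra on $|P|$. Pull them back to $K$. Each is then the fibre of a map $F\to\Sigma^{2p-1}F$ of constant local systems. Such a map is an element of
\[ \bigoplus_iH^i(K;\F_p)\otimes\mathcal A^{2p-1-i}, \]
where $\mathcal A$ is the Steenrod algebra. Since $\mathcal A^{2p-4}=0$, only $i=0$ contributes. Hence $Y_0$ and $Y_3$ are constant on $K$, as local systems of spectra.

In particular, the constant sphere maps to $Y_3$ over $K$, hitting the generator of $\pi_0$. By (\ref{square}) the class $y$ lifts to the cohomology of $K$ with coefficients in the spectrum $Y_0$. So $\kappa(y)=0$, where $\kappa\in\mathcal A^{2p-1}$ is the $k$-invariant of that spectrum.

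But the spectrum $Y_0$ is a $\BP$-module with $v_1:\pi_0\to\pi_q$ bijective. It therefore receives a map from $\BP$ which is reduction modulo $p$ on $\pi_0$ and $\pi_q$. The first $k$-invariant of the spectrum $\BP$ is a unit multiple of the integral operation $\beta\mathcal P^1$. Hence $\kappa$ agrees with a unit multiple of $\beta\mathcal P^1$ on reductions of integral classes. This contradicts (\ref{steenrod}).
\end{proof}

\section{Small subgroups of the stabiliser group}\label{stabiliser}

Fix $n\geq1$ and put $d:=n^2+n$. Let $E$ be the Morava $E$-theory of the Honda formal group of height $n$ over $\F:=\F_{p^n}$, and put $W:=W(\F)$. We write $\mg_E$ for the maximal ideal of $E_0=W[[u_1,\ldots,u_{n-1}]]$. The extended stabiliser group $\mathbb G=\mathcal O_D^\times\rtimes\mathrm{Gal}(\F/\F_p)$ acts on $E$ by $E_\infty$-maps \cite{GH}; here $\mathcal O_D$ is the endomorphism ring of the formal group, which is free of rank $n^2$ over $\Z_p$.

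\subsection{The ring of operations}

Let $\mu\subseteq\Z_p^\times\subseteq\mathbb G$ be the central subgroup of order $p-1$, and put
\[ \EE:=E^{h\mu},\qquad A:=\End(\EE),\qquad G:=\mathbb G/\mu. \]
Then $\pi_*\EE=E_0[w^{\pm1}]$ with $|w|=q$. The ring $E^*E$ is the completed twisted group ring $E_*[[\mathbb G]]$ \cite{H}. Cutting down by the idempotent attached to $\mu$ gives $\pi_*A=(\pi_*\EE)[[G]]$. So $A$ is sparse, with
\[ \Lambda=E_0[[G]]\qquad\mbox{and}\qquad L=\Lambda w=w\Lambda. \]

By S. Chadwick and M. Mandell \cite{CM} there is an $E_2$-map $\BP\to\mathrm{MU}_{(p)}$, and every complex orientation of an even $E_2$-ring lifts to an $E_2$-map. Thus there are $E_1$-maps $\BP\to\EE\to A$. We choose the generators so that $v_1=u_1w$ if $n\geq2$ and $v_1=w$ if $n=1$. By naturality,
\begin{equation}\label{topological}
\gamma_A\mbox{ restricts to }v_1\gamma_{\BP}\mbox{ in }\THH^{2p}(\Zp,L),
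\end{equation}
where $v_1\gamma_{\BP}$ denotes the image of $\gamma_{\BP}$ under $\Zp v_1\to L$.

\subsection{The commutative limit}

For $j\geq2$ the group $U_j:=1+p^j\mathcal O_D$ is a uniform open normal subgroup of $G$. Put $\Lambda_j:=E_0[[U_j]]\subseteq\Lambda$. This is a complete local ring with residue field $\F$ and maximal ideal $\mg_j$, say. The coset decomposition shows that $\Lambda$ is finite free over $\Lambda_j$ on either side, and that $\Lambda_jw$ is a direct summand of $L$ as a $\Lambda_j$-bimodule.

Choose a $\Z_p$-basis $(b_i)$ of $\mathcal O_D$, and put $g_i:=\exp(p^jb_i)\in U_j$ and $t_i:=g_i-1\in\Lambda_j$. Consider the commutative regular local ring
\[ R:=W[[u_1,\ldots,u_{n-1},t_1,\ldots,t_{n^2}]] \]
of dimension $d$, with maximal ideal $\mg$.

\begin{prop}\label{limit}
i) For large $j$, the $\mg_j$-adic associated graded ring of $\Lambda_j$ is the commutative polynomial ring over $\F$ on the classes of $p$, the $u_i$ and the $t_i$. In particular $\Lambda_j$ and $\Lambda$ are Noetherian.\\
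ii) For each $c$ and all large $j$, matching the variables gives an isomorphism $\Lambda_j/\mg_j^c\simeq R/\mg^c$, and conjugation by $w$ is the identity on this quotient.
\end{prop}

\begin{proof}
We use M. Lazard's description of $\Z_p[[U_j]]$, see \cite{L}, Chapitre III and \cite{V}, section 3. Its elements are the ordered power series in the $t_i$. Since $[U_j,U_j]\subseteq U_{2j}=U_j^{p^j}$ and $j\geq2$, its associated graded ring for the maximal ideal is polynomial on $p$ and the $t_i$.

Consequently the elements of $\Lambda_j$ are uniquely ordered power series in the $u_i$ and $t_i$ with coefficients in $W$. Filter them by total order, counting $p$ as a variable. For $a\in E_0$ we have
\[ t_ia-at_i=(g_i(a)-a)g_i. \]
By continuity of the action, $U_j$ acts trivially on $E_0/\mg_E^3$ for large $j$. Then $g_i(a)-a\in\mg_E^{s+2}$ for $a\in\mg_E^s$. So the filtration is multiplicative, with the associated graded ring stated in i), and it is the $\mg_j$-adic filtration.

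Given $c$, for large $j$ the group $U_j$ acts trivially on $E_0/\mg_E^c$ and on $E_q/\mg_E^cE_q$. Moreover $h-1\in\mg_j^c$ for all $h\in U_j^{p^j}$ when $j$ is large. Hence $\Lambda_j/\mg_j^c$ is commutative and centralised by $w$. It is a quotient of $R/\mg^c$, and by i) it has the same length.
\end{proof}

Fix a non-principal ultrafilter on the set of large $j$, and let $\Lambda_\infty$ be the ultraproduct of the $\Lambda_j$. Since $R/\mg^c$ is finite, Proposition \ref{limit} gives compatible maps $\Lambda_\infty\to R/\mg^c$, and so a ring homomorphism $\Lambda_\infty\to R$.

\begin{prop}\label{comparison}
Let $B$ be a finite quotient ring of $R$, and let $M$ be a functor from a finite poset $P$ to finite $B$-modules. Then the restriction maps
\[ \THH^*(R,B)\longrightarrow\THH^*(\Lambda_\infty,B)\quad\mbox{and}\quad\Ext^*_{R[P]}(M,M)\longrightarrow\Ext^*_{\Lambda_\infty[P]}(M,M) \]
are bijective.
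\end{prop}

\begin{proof}
The ring $\Lambda_j$ is complete. So by Proposition \ref{limit}, i) the Koszul resolution of $\F$ over its associated graded ring lifts to a free resolution of $\F$ over $\Lambda_j$. The ranks do not depend on $j$, and the ultraproduct of these resolutions is a finite free resolution of $\F$ over $\Lambda_\infty$.

Tensoring it with $R$ gives a complex of finite free $R$-modules whose differentials have entries in $\mg$, with linear part the Koszul complex. As $R$ is complete, this complex resolves $\F$. Thus $R\otimes_{\Lambda_\infty}\F\simeq\F$. By induction on the length,
\[ R\otimes_{\Lambda_\infty}M'\simeq M'\quad\mbox{for every $R$-module $M'$ of finite length.} \]
The assertion about $\Ext$ follows by adjunction.

For $S=R$ or $S=\Lambda_\infty$, the groups $\THH^*(S,B)$ are computed by the $B$-bimodule maps from $B\otimes_SB$ to $B$. Since $B\otimes_{\Lambda_\infty}B\simeq B\otimes_R(R\otimes_{\Lambda_\infty}B)\simeq B\otimes_RB$, the assertion about $\THH$ follows too.
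\end{proof}

\subsection{Detection on finite modules}

Put
\[ m:=d-2\qquad\mbox{and}\qquad e:=\max(0,\,2p+10-d), \]
so that $m+e\geq2p+8$. If $d\geq2p+10$ then $\Box^e$ is a point, and the diagram in the next theorem is a single module.

\begin{theorem}\label{detection}
Let $\gamma\in\THH^{2p}(\Lambda,L)$ be any class which restricts to $v_1\gamma_{\BP}$ in $\THH^{2p}(\Zp,L)$. Then there is a functor $\tilde M$ from $\Box^e$ to $\Lambda$-modules of finite length such that
\[ \gamma(\tilde M)\neq0\quad\mbox{in}\quad\Ext^{2p}_{\Lambda[\Box^e]}(\tilde M,L\otimes_\Lambda\tilde M). \]
\end{theorem}

\begin{proof}
Rename the $d-1$ variables of $R$ as $u,x_1,\ldots,x_m$, where $u=u_1$ if $n\geq2$ and $u=t_1$ if $n=1$. Then $v_1=u^\varepsilon w$, with $\varepsilon=1$ in the first case and $\varepsilon=0$ in the second. Put
\[ B:=R/(p,u^2,x_1^r,\ldots,x_m^r). \]

Let $N$ be a functor on $\Box^m\times\Box^e$ as in Theorem \ref{diagram}. Define a functor $M$ from $\Box^e$ to finite $B$-modules by
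\[ M(z):=\F[u]/(u^2)\otimes_{\F_p}\bigoplus_{a\in\Box^m}N(a,z). \]
Here $x_i$ acts by the transition map in the $i$-th direction, and by zero where this would leave $\Box^m$.

For large $j$, Proposition \ref{limit} makes $B$ a quotient ring of $\Lambda_j$, and $\lambda w\mapsto\lambda$ defines a map of bimodules $\Lambda_jw\to B$. We show that $\tilde M_j:=\Lambda\otimes_{\Lambda_j}M$ has the required property for some $j$. Assume on the contrary that $\gamma(\tilde M_j)=0$ for all large $j$.

\medskip
{\em Restriction to $U_j$.} Let $\gamma_j\in\THH^{2p}(\Lambda_j,B)$ be obtained by restricting $\gamma$ and applying $L\to\Lambda_jw\to B$. There are maps of diagrams of $\Lambda_j$-modules
\[ M\longrightarrow\tilde M_j\qquad\mbox{and}\qquad L\otimes_\Lambda\tilde M_j=L\otimes_{\Lambda_j}M\longrightarrow M, \]
the second induced by $L\to B$ and the action of $B$. By naturality they carry $\gamma(\tilde M_j)$ to $\gamma_j(M)$. So $\gamma_j(M)=0$ in $\Ext^{2p}_{\Lambda_j[\Box^e]}(M,M)$.

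The restriction of $\gamma_j$ to $\Zp$ does not depend on $j$. It is $u^\varepsilon\bar\gamma_{\BP}$, where $\bar\gamma_{\BP}\in\THH^{2p}(\Zp,\F_p)$ is the reduction of $\gamma_{\BP}$.

\medskip
{\em Passage to the limit.} The ultraproduct is an exact, lax symmetric monoidal functor on sequences of spectra. It takes the constant sequences $B$ and $M(z)$ to themselves, since these are finite groups. Applied to the bimodule maps $\gamma_j:\Lambda_j\to\Sigma^{2p}B$, it therefore gives a class in $\THH^{2p}(\Lambda_\infty,B)$.

The value of this class on $M$ is the ultraproduct of the maps $\gamma_j(M)$, hence zero. Its restriction to $\Zp$ is $u^\varepsilon\bar\gamma_{\BP}$. By Proposition \ref{comparison} we obtain a class $\delta\in\THH^{2p}(R,B)$ such that
\begin{equation}\label{delta}
\delta(M)=0\ \mbox{ in }\Ext^{2p}_{R[\Box^e]}(M,M)\qquad\mbox{and}\qquad\delta|_{\Zp}=u^\varepsilon\bar\gamma_{\BP}.
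\end{equation}

\medskip
{\em Extraction of a homogeneous component.} Regard $R$ as a category with one object. There is a linear functor
\[ \varphi:\Zp[\Box^m]\longrightarrow R,\qquad(a\leq b)\longmapsto x^{b-a}. \]
The restricted bimodule $\varphi^*B$ has the value $B$ at every pair $(a,b)$. Choose an $\F_p$-linear retraction $\tau:\F\to\F_p$, and define
\[ \pi:\varphi^*B\longrightarrow\F_p[\Box^m] \]
at $(a,b)$ by applying $\tau$ to the coefficient of $u^\varepsilon x^{b-a}$, and by zero unless $a\leq b$. This is a map of bimodules, because the exponents $b_i-a_i$ that occur are less than $r$.

By (\ref{delta}), the class $\pi_*\varphi^*\delta\in\THH^{2p}(\Zp[\Box^m],\F_p[\Box^m])$ restricts to $\bar\gamma_{\BP}$ at each element of $\Box^m$. The poset $\Box^m$ is contractible, so Proposition \ref{constant} gives
\[ \pi_*\varphi^*\delta=\bar\gamma_{\BP}[\Box^m]. \]

The functor $\varphi^*M$ on $\Box^m\times\Box^e$ has the value $M(z)$ at $(a,z)$. Let $\iota:N\to\varphi^*M$ be the inclusion of the summand $1\otimes N(a,z)$. Let $\rho:\varphi^*M\to N$ be the projection to $\F u^\varepsilon\otimes N(a,z)$ followed by $\tau$. Both are maps of functors, and
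\[ \rho(\xi\cdot\iota(\nu))=\pi(\xi)\cdot\nu\qquad\mbox{for }\xi\in(\varphi^*B)(a,b)\mbox{ and }\nu\in N(a,z). \]
Naturality of values now gives
\[ \gamma_{\BP}(N)=(\pi_*\varphi^*\delta)(N)=\rho\circ\varphi^*(\delta(M))\circ\iota=0, \]
contrary to Theorem \ref{diagram}.
\end{proof}

\begin{remark}
The class $\gamma$ is arbitrary apart from its restriction to $\Zp$. We have therefore not had to compute $\gamma_A$, and the theorem applies equally to the difference of two $k$-invariants. This is what will exclude all algebraic models at once.
\end{remark}

\section{Algebraicity and the realisation of comodules}\label{range}

\subsection{The main theorem}

A triangulated category is {\em algebraic} if it is triangulated equivalent to the homotopy category of a pretriangulated differential graded category, equivalently of a $\Z$-linear stable $\infty$-category; see \cite{Sch} for a discussion. This property passes to full triangulated subcategories.

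We retain the notation of section \ref{stabiliser}. The categories of $E_*E$-comodules and of $E(n)_*E(n)$-comodules are equivalent, compatibly with homology \cite{HS}, \cite{N}, so part i) below may be read in either one.

\begin{theorem}\label{main}
Let $p$ be odd and $n\geq1$. Let $\Ch$ be a full stable subcategory of spectra which contains $\EE$, for example the category of $E(n)$-local or of $K(n)$-local spectra.\\
i) If $n^2+n\geq2p+10$, there is an $E_*E$-comodule of finite length which is not isomorphic to $E_*X$ for any spectrum $X$.\\
ii) If $n^2+n\geq2p+10$, the triangulated category $h\Ch$ is not algebraic.\\
iii) If $k\geq\max(3,\,2p+13-(n^2+n))$, there is no $\Z$-linear stable $\infty$-category $\Ch'$ with $h_k\Ch\simeq h_k\Ch'$.
\end{theorem}

\begin{proof}
i) Here $e=0$. By (\ref{topological}) and Theorem \ref{detection} there is a $\Lambda$-module $M$ of finite length with $\gamma_A(M)\neq0$. The graded module $E_*\otimes_{E_0}M$ is killed by a power of $\mg_E$ and carries a continuous semilinear action of $\mathbb G$. Since $E_*E/\mg_E^c$ is the ring of continuous functions from $\mathbb G$ to $E_*/\mg_E^c$ \cite{H}, it is an $E_*E$-comodule of finite length.

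Suppose that it is isomorphic to $E_*X$. Then $\EE\wedge X$ is an $A$-module whose homotopy is the module of $\mu$-invariants, namely $\pi_*\EE\otimes_{E_0}M$. The action of $\Lambda$ on $\pi_0$ is the given one. Indeed, both actions are continuous, $M$ being finite and $\Lambda$ compact and Noetherian, and they agree on $E_0$ and on $G$. So $\tau_{[0,q]}(\EE\wedge X)$ is a lift of $M$, contrary to Proposition \ref{obstruction}, i).

\medskip
ii) Again $e=0$. Suppose given a triangulated equivalence $h\Ch\simeq h\Ch'$ with $\Ch'$ stable and $\Z$-linear. Let $\EE'$ be the image of $\EE$, and put $A':=\End(\EE')$. The equivalence identifies $\pi_*A'$ with $\pi_*A$. So $A'$ is sparse, and it is a $\Zp$-algebra because it is a $\Z$-algebra with $p$-local homotopy groups.

The functor $\Hom(-,\EE)$ identifies the stable subcategory of $\Ch^{\op}$ generated by $\EE$ with the category of finite $A$-modules, and likewise for $A'$. The ring $\Lambda$ is Noetherian, so Proposition \ref{obstruction}, ii) applies to every $\Lambda$-module of finite length. Thus
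\[ \gamma:=\gamma_A-\gamma_{A'}\in\THH^{2p}(\Lambda,L) \]
has the value zero on all of them. But by (\ref{linear}) and (\ref{topological}) it restricts to $v_1\gamma_{\BP}$. This contradicts Theorem \ref{detection}.

\medskip
iii) The assumption says that $k\geq e+3$. Suppose that $h_k\Ch\simeq h_k\Ch'$. We use that an equivalence between the homotopy $3$-categories of two stable $\infty$-categories induces a triangulated equivalence of their homotopy categories \cite{P}. (It identifies the homotopy categories of squares, and whether a square is a pushout can be read off from the $1$-truncated mapping spaces.) Define $\EE'$ and $A'$ as in ii).

As an $\infty$-category, $\Box^e$ is equivalent to a product of $e$ spines, which is a simplicial set of dimension at most $e$. Induction over its cells shows that
\[ \Fun(\Box^e,\Ch^{\op})\longrightarrow\Fun(\Box^e,h_k\Ch^{\op}) \]
is essentially surjective, and bijective on $\pi_i$ of mapping spaces for $i<k-e$. The same holds for $\Ch'$. We obtain an equivalence
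\[ h_3\Fun(\Box^e,\Ch^{\op})\simeq h_3\Fun(\Box^e,\Ch'^{\,\op}), \]
and hence a triangulated equivalence of homotopy categories.

This equivalence commutes with evaluation at the elements of $\Box^e$. It takes the diagram with value $\EE$ on $\{b\mid b\geq a\}$ and zero elsewhere to the corresponding diagram for $\EE'$. These diagrams generate the categories of finite $A[\Box^e]$-modules and finite $A'[\Box^e]$-modules. By compatibility with evaluation, the resulting identification of $\pi_*A[\Box^e]$ with $\pi_*A'[\Box^e]$ is the one induced by $\pi_*A\simeq\pi_*A'$.

Proposition \ref{obstruction}, ii) now shows that $\gamma_A-\gamma_{A'}$ has the value zero on every functor from $\Box^e$ to $\Lambda$-modules of finite length. As in ii), this contradicts Theorem \ref{detection}.
\end{proof}

\subsection{Comparison with Franke's bound}

We combine Theorem \ref{main} with the theorem (\ref{franke}) of Patchkoria and Pstr\k{a}gowski. The category $\mathcal D(E(n)_*E(n))$ occurring there is $\Z$-linear.

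\begin{cor}\label{depth}
Suppose that $n\geq1$ and $2p-2>n^2+n$. Let $k(n,p)$ be the largest $k$ such that $h_k\Sp_{E(n)}$ is the homotopy $k$-category of a $\Z$-linear stable $\infty$-category. Then
\[ 2p-2-(n^2+n)\ \leq\ k(n,p)\ \leq\ 2p+12-(n^2+n). \]
\end{cor}

\begin{proof}
The lower bound is (\ref{franke}) and the upper bound is Theorem \ref{main}, iii).
\end{proof}

\begin{cor}\label{exact}
Let $n\geq1$, put $t:=(n^2+n)/2$, and suppose that none of the integers $t-4,\ldots,t+2$ is prime. Then, for every prime $p$, the triangulated category $h\Sp_{E(n)}$ is algebraic if and only if $2p-2>n^2+n$. The hypothesis holds for a set of $n$ of natural density one.
\end{cor}

\begin{proof}
If $p\geq t+3$, then (\ref{franke}) holds with $k=4$ and the category is algebraic. If $p\leq t-5$ is odd, Theorem \ref{main}, ii) shows that it is not.

Let $p=2$. In an algebraic triangulated category, the identity of a cone of multiplication by $2$ is killed by $2$ \cite{Sch}. This fails for the $E(n)$-local spectrum $KO_{(2)}$, since $\pi_2(KO/2)=\Z/4$. By hypothesis there are no other primes to consider.

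For the last assertion fix an integer $c$. The polynomial $(n^2+n)/2+c$ has a root modulo every odd prime $\ell$ for which $1-8c$ is a square modulo $\ell$. The sum of $1/\ell$ over these primes diverges. Sieving by finitely many of them bounds the upper density of the set of $n$ at which the polynomial is prime by $\prod(1-1/\ell)$, which is arbitrarily small.
\end{proof}

For $n=15$ the seven integers are $116,\ldots,122$, which gives the example in the introduction.

\begin{remark}
Every comodule is the homology of an object of $\mathcal D(E(n)_*E(n))$, namely of itself with the zero differential. So for odd $p$ and $n^2+n\geq2p+10$, Theorem \ref{main}, i) also excludes any equivalence $h\Sp_{E(n)}\simeq h\mathcal D(E(n)_*E(n))$ compatible with homology, whether or not it is triangulated. In the language of \cite{N}, the offending comodule is a sheaf of finite length on the stack of formal groups of height at most $n$, supported on the stratum of height $n$.
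\end{remark}

\begin{remark}
The constant $2p+10$ arises as follows. The Moore space needs $2p+4$ directions, the $3$-sphere two, and the Yoneda extension two more. One variable carries $v_1$, and the last dimension of $R$ is that of $p$. We do not claim that this count is optimal. Any smaller grid in Theorem \ref{diagram} would improve the constants in Theorem \ref{main} by the same amount.
\end{remark}

\end{document}
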